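\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\pa}{\mathsf{a}}
\newcommand{\pb}{\mathsf{b}}
\newcommand{\pc}{\mathsf{c}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Schwartz's conjecture with two small angles]{Schwartz's Conjecture for Triangle Groups\\ with Two Small Angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

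\begin{document}

\begin{abstract}
Schwartz conjectured that a complex hyperbolic $(p,q,r)$ triangle group, $p\le q\le r$, is discrete and faithful exactly when two particular words $W_A$ and $W_B$ are not elliptic. The case $(\infty,\infty,\infty)$ is the Goldman--Parker theorem, and the case $(p,\infty,\infty)$ was settled recently by Gongopadhyay and Pratoussevitch.

We prove the conjecture for every $p\ge3$ whenever $q\ge50$, including the parameters at which a word is parabolic. Only finitely many pairs $(p,q)$ remain. The main tool is a trapping criterion that does not require the group to be a free product.
\end{abstract}
\maketitle

\section{Introduction}

For $3\le p\le q\le r\le\infty$ let
\[
\Gamma=\bigl\langle \varepsilon_1,\varepsilon_2,\varepsilon_3\ \big|\ \varepsilon_j^2,\ (\varepsilon_2\varepsilon_3)^p,\ (\varepsilon_3\varepsilon_1)^q,\ (\varepsilon_1\varepsilon_2)^r\bigr\rangle ,
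\]
where relations with infinite exponent are omitted. Write $c_n=\cos(\pi/n)$ and $s_n=\sin(\pi/n)$. Consider complex geodesics $C_1,C_2,C_3$ in the complex hyperbolic plane whose unit polar vectors are linearly independent and satisfy
\[
|\ip{N_2}{N_3}|=c_p,\qquad |\ip{N_3}{N_1}|=c_q,\qquad |\ip{N_1}{N_2}|=c_r .
\]
Sending $\varepsilon_j$ to the complex reflection $I_j$ of order two in $C_j$ defines $\rho_\alpha\colon\Gamma\to PU(2,1)$. Its conjugacy class depends only on
\[
\alpha=\arg\bigl(\ip{N_1}{N_2}\ip{N_2}{N_3}\ip{N_3}{N_1}\bigr),
\]
and after complex conjugation we may take $\alpha\in[0,\pi]$. Put
\[
W_A=I_1I_3I_2I_3,\qquad W_B=I_1I_2I_3 .
\]
Schwartz \cite[Conjecture 5.1]{S-ICM} conjectured that $\rho_\alpha$ is a discrete embedding if and only if neither word is elliptic. For $p=q=r=\infty$ this is the Goldman--Parker theorem \cite{GP,S-Ann,S-GT,GoPr1}, and for $q=r=\infty$ it is proved in \cite{GoPr2}. We show that the two cusps in the latter result can be replaced by any two angles of at most $\pi/50$.

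\begin{theorem}\label{thm:main}
Let $3\le p\le q\le r\le\infty$ and $q\ge50$. Then $\rho_\alpha$ is a discrete embedding if and only if neither $W_A$ nor $W_B$ is elliptic.
\end{theorem}

Thus the conjecture holds, for all $r$, outside a finite list of pairs $(p,q)$. We do not prove the full conjecture: our estimates say nothing about $q\le49$. The case $p=\infty$ is the Goldman--Parker theorem, so we assume throughout that $p$ is finite and $q\ge50$.

\subsection{Idea of the proof}
Put the vertex $C_2\cap C_3$ at the centre $0$ of the ball, and let $\Gamma_0=\langle I_2,I_3\rangle$. Let $B$ be the set of points at least as close to $I_1(0)$ as to $0$. For most parameters $B$ is disjoint from $h(B)$ for every $h\in\Gamma_0$ other than $1,I_2,I_3$. When $W_B$ is nearly parabolic this fails for two rotations. As in \cite{GoPr1,GoPr2}, we then cut $B$ along two walls and add two caps.

The new difficulty comes from $I_2$ and $I_3$. If $r$ is finite, then $B$ meets $I_2(B)$, and the relation $(I_1I_2)^r=1$ shows that no change of $B$ can restore the usual ping-pong. We therefore treat a whole block $I_1(I_2I_1)^{n-1}$ as one move. This block is itself a complex reflection, so it has its own half-space, and the relation allows us to assume $n\le r/2$. One quadratic inequality shows that all these half-spaces lie in the union of $B$ and a small box around the vertex $C_1\cap C_2$. The box is independent of $n$. For $q\ge50$ the boxes at the two vertices avoid the other regions involved, and an induction on words goes through.

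\subsection{The interval of discrete embeddings}
Schwartz also predicted that the discrete embeddings form a closed interval. This follows from Theorem~\ref{thm:main} and a trace calculation.

\begin{theorem}\label{thm:interval}
Let $p$ be finite and $q\ge50$. The values $\alpha\in[0,\pi]$ for which $\rho_\alpha$ is a discrete embedding form an interval $[\alpha_c,\pi]$. At $\alpha_c$ the word $W_A$ is parabolic if $p\le9$, and the word $W_B$ is parabolic if $p\ge10$.
\end{theorem}

\subsection{Relation to earlier work}
Table~\ref{tab:known} lists the cases of the conjecture known to us. Schwartz's horotube surgery theorem \cite{S-Book} treats all sufficiently large $p$, but it gives no bound and so decides no particular finite triple. As far as we know, the only explicit triples of finite orders for which the conjecture had been proved are $(3,3,r)$. The question of which word becomes elliptic first is studied in general by Grossi \cite{Gr} and by Liao and Parker \cite{LP}.

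\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}p{0.33\textwidth}p{0.61\textwidth}@{}}
\hline
\textbf{Triples} & \textbf{Reference}\\
\hline
$(\infty,\infty,\infty)$ & Goldman--Parker \cite{GP}, Schwartz \cite{S-Ann,S-GT}; short proof in \cite{GoPr1}\\
$p$ large, no explicit bound & Schwartz \cite{S-Book}\\
$(3,3,r)$ & Parker--Wang--Xie \cite{PWX}\\
$(3,q,\infty)$ & Parker--Will, Han, Xu--Wang--Xie; see \cite[\S1.6]{GoPr2}\\
$(4,4,\infty)$ & Jiang--Wang--Xie \cite{JWX}\\
$(p,\infty,\infty)$ & Gongopadhyay--Pratoussevitch \cite{GoPr2}; for $p\le8$ also Xu--Zhang \cite{XZ}\\
$(p,q,r)$ with $q\ge50$ & Theorem~\ref{thm:main}\\
\hline
\end{tabular}
\medskip
\caption{Known cases of Schwartz's conjecture.}\label{tab:known}
\end{table}

Our proof builds on the work of Gongopadhyay and Pratoussevitch. The wall attached to $W_B$, the caps and the trapping region come from \cite{GoPr1}. From \cite{GoPr2} we take the half-space at the finite vertex, its separation from its images by linear inequalities, the wedge, and the use of cones to separate the caps from their mirror images. Sections~\ref{sec:ball} and~\ref{sec:wall} extend these constructions to finite $q$ and $r$. Our estimates there are different: we define the wall through a three-term recurrence, which also covers the parabolic parameter, and we control the caps by one inequality in the plane. The groups in \cite{GoPr1,GoPr2}, like the ultra-parallel groups classified in \cite{GoPr3}, are free products. The steps that go beyond free products are Theorem~\ref{thm:criterion} and Section~\ref{sec:vertices}.

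\subsection*{Organisation}
Section~\ref{sec:setup} sets up coordinates, and Section~\ref{sec:criterion} proves the criterion. Sections~\ref{sec:ball} and~\ref{sec:wall} deal with the vertex of order $p$. Section~\ref{sec:vertices} deals with the other two vertices and proves Theorem~\ref{thm:main}. Theorem~\ref{thm:interval} is proved in Appendix~\ref{app:interval}.

\section{Ball coordinates and the normal form}\label{sec:setup}

\subsection{The ball model}
See \cite{G} for background. Let $(z,w)=z_1\bar w_1+z_2\bar w_2$ on $\C^2$, and give $\C^2\times\C$ the form $\ip{(z,x)}{(w,y)}=(z,w)-x\bar y$. A point $z$ of the open unit ball $\BB$ corresponds to the vector with last coordinate $1$. A unit positive vector $N$ defines the reflection $I_N(u)=-u+2\ip uN N$ in $SU(2,1)$.

Let $N$ have components $\nn\in\C^2$ and $t>0$, so that $|\nn|^2=1+t^2$. Put
\[
A_N(z)=1+2t^2-2t\,(z,\nn),\qquad B_N=\{z\in\BB:|A_N(z)|\le1\}.
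\]
Then $\Re A_N>0$ on $\BB$, and
\begin{equation}\label{eq:reflection}
I_Nz=\frac{z-2\bigl((z,\nn)-t\bigr)\nn}{A_N(z)},\qquad A_N(I_Nz)=\frac1{A_N(z)} .
\end{equation}
The set $B_N$ is the closed half-space of points at least as close to $I_N(0)$ as to $0$. We call it the \emph{half-space of} $I_N$. By \eqref{eq:reflection}, $I_N$ maps $\BB\setminus B_N$ into $B_N$.

\subsection{The normal form}
Put $\phi=\pi/p$ and $\mm_j=(\cos j\phi,\sin j\phi)$. We may assume that $N_2$ and $N_3$ are the vectors $\mm_0$ and $\mm_1$ of $\C^2\times\{0\}$, and that $N_1$ has components $\nn$ and $t>0$. Then $\Gamma_0=\langle I_2,I_3\rangle$ acts on $\BB$ as the real dihedral group of order $2p$. We identify it with $\langle\varepsilon_2,\varepsilon_3\rangle$. Its reflections are $f_j(z)=z-2(z,\mm_j)\mm_j$, $j\in\Z/p$, with $f_0=I_2$ and $f_1=I_3$. Write
\[
A=A_{N_1},\qquad B=B_{N_1},\qquad C=1+2t^2,\qquad \epsilon=\frac1{1+t^2},\qquad a_j=(\nn,\mm_j).
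\]
We have $|a_0|=c_r$, $|a_1|=c_q$ and $a_0\bar a_1=c_qc_re^{i\alpha}$. The coordinates of $\nn$ are $a_0$ and $a_\perp=(a_1-c_pa_0)/s_p$. Hence
\begin{equation}\label{eq:delta}
\delta:=s_p^2t^2=c_p^2+c_q^2+c_r^2-1-2c_pc_qc_r\cos\alpha .
\end{equation}
This is an increasing function of $\alpha$, and we use it as the parameter. Put
\[
\pa=s_p^2,\quad \pb=s_q^2,\quad \pc=s_r^2,\qquad S=\pa+\pb+\pc,\qquad S_2=\pa\pb+\pb\pc+\pc\pa-\pa\pb\pc .
\]
The hypothesis $q\ge50$ enters through the bounds
\[
\pc\le\pb\le\min(\pa,\,0.004),\qquad s_q<0.0628,\qquad c_q>0.998 .
\]

Let $R\in\{I_2I_3,I_3I_2\}$. It is a real rotation through $\pm2\phi$, so
\[
\epsilon\,(\nn,R^j\nn)=\cos2j\phi-i\beta\sin2j\phi,\qquad |\beta|=2\epsilon\,|\Im(a_0\bar a_\perp)|\le1 .
\]
We choose $R$ so that $\beta\ge0$, and we put
\begin{equation}\label{eq:Xij}
\Xi_j=(\nn,\nn-R^j\nn)=2(1+t^2)\sin j\phi\,(\sin j\phi+i\beta\cos j\phi),\qquad \Xi=\Xi_1=X+iY .
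\end{equation}

\begin{lemma}\label{lem:invariants}
We have $|\Xi_j|\ge2c_p|\Xi|$ for $2\le j\le p/2$, and
\begin{gather}
X=2(\delta+\pa)=\frac{2\delta}{1-\epsilon}=\frac{2\pa}\epsilon,\qquad Y^2=16\delta-4(S+\delta)^2+16S_2,\label{eq:XY}\\
|\Xi|^2=16\delta-8(\delta-\pa)(\pb+\pc)-4(\pb-\pc)^2-16\pa\pb\pc\ \ge\ 15.93\,\delta,\label{eq:Xi}\\
\operatorname{tr}W_B=-1-4\delta\pm2iY .\label{eq:trace}
\end{gather}
Moreover $\epsilon\,|(\nn,f_j\nn)|\le\sqrt{1-\beta^2}$ for all $j$, and
\begin{equation}\label{eq:beta}
1-\beta^2=\frac{\bigl(1-2\epsilon+\epsilon(\pb+\pc)\bigr)^2}{1-\pa}+\frac{\epsilon^2(\pb-\pc)^2}{\pa}.
\end{equation}
\end{lemma}

\begin{proof}
The first claim holds because $\sin x$ and $\sin^2x+\beta^2\cos^2x$ are nondecreasing on $[0,\pi/2]$. From \eqref{eq:Xij} we get the value of $X$ and $Y=4c_pc_qc_r\sin\alpha$. By \eqref{eq:delta}, $2c_pc_qc_r\cos\alpha=2-S-\delta$. This gives \eqref{eq:XY} and the identity in \eqref{eq:Xi}. Since $8\pa\pb\ge4\pb^2+16\pa\pb\pc$, that identity gives $|\Xi|^2\ge(16-0.064)\delta$.

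The word $W_B$ is conjugate to $(R^{\pm1}\oplus1)I_1$, whose trace is $-1-2\cos2\phi+2\bigl((R^{\pm1}\nn,\nn)-t^2\bigr)$. This is \eqref{eq:trace}. Finally,
\[
\epsilon\,(\nn,f_j\nn)=1-2\epsilon|a_j|^2=\epsilon\bigl(|a_\perp|^2-|a_0|^2\bigr)\cos2j\phi-2\epsilon\Re(a_0\bar a_\perp)\sin2j\phi
\]
is a sinusoid of amplitude $\sqrt{1-\beta^2}$. If $u_0,u_1$ are its values at $j=0,1$, the squared amplitude is $(u_0+u_1)^2/(4c_p^2)+(u_0-u_1)^2/(4s_p^2)$. This is \eqref{eq:beta}.
\end{proof}

\begin{lemma}[The word $W_A$]\label{lem:WA}
The word $W_A$ is not elliptic if and only if
\[
\delta\ge\delta_A:=\pa+\pb-\tfrac12\pc-2\pa\pb ,
\]
and it is parabolic when $\delta=\delta_A$. If $\delta\ge\delta_A$, then:
\begin{enumerate}
\item $|a_j|\ge1$ for $j\not\equiv0,1\pmod p$, and so $|a_j|\ge c_q$ for all $j$;
\item $\delta_A\ge0.99\,\pa$, and so $t^2\ge0.99$ and $C\ge2.98$;
\item if $\delta\le0.26$, then $p\ge6$ and $\delta_A\ge\pa$, and so $t\ge1$ and $\epsilon\le\frac12$.
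\end{enumerate}
\end{lemma}

\begin{proof}
We have $W_A=I_1f_2$. It is elliptic, parabolic or loxodromic according as $|a_2|<1$, $=1$ or $>1$. From $a_2=2c_pa_1-a_0$ and $a_{-1}=2c_pa_0-a_1$ we find
\[
|a_2|^2-1=2(\delta-\delta_A),\qquad |a_{-1}|^2-|a_2|^2=(4c_p^2-1)(c_r^2-c_q^2)\ge0 .
\]
As a function of $j\in\R/p\Z$, $|a_j|^2$ is a constant plus a sinusoid of period $p$. Suppose that $|a_j|<1$ for some $j\in(2,p-1)$. Then the set where $|a_j|<1$ is an arc inside $(2,p-1)$, and $|a_j|>1$ off the closure of this arc. This contradicts $|a_0|\le1$ and proves (1).

For (2) and (3) use $\delta_A\ge\pa+\pb(\frac12-2\pa)$, and note that $\pa>0.34$ if $p\le5$, while $\pa\le\frac14$ if $p\ge6$.
\end{proof}

In Sections~\ref{sec:ball}--\ref{sec:vertices} we assume that $W_A$ is not elliptic, except in the proof of necessity.

\section{The trapping criterion}\label{sec:criterion}

Put $\ell_2=r$ and $\ell_3=q$, so that $I_1I_i$ has order $\ell_i$. For $i\in\{2,3\}$ let $i'$ be the other index. For integers $1\le n\le\ell_i/2$ the element
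\[
\sigma_{i,n}=I_1(I_iI_1)^{n-1}
\]
is a complex reflection that does not fix $0$. Let $B_{i,n}$ be its half-space. Thus $B_{i,1}=B$.

\begin{thm}[Trapping criterion]\label{thm:criterion}
Let $\HH,E_2,E_3$ be subsets of $\BB$, and put
\[
K=I_1(B\cap\HH),\qquad V=B\cup K,\qquad U=V\setminus\HH .
\]
Assume the following for $i=2,3$, where $h$ ranges over $\Gamma_0$.
\begin{enumerate}
\item[\textup{(T1)}] $V\cup E_2\cup E_3$ is disjoint from a neighbourhood of $0$.
\item[\textup{(T2)}] $I_1h(U)\subset U$ for $h\notin\{1,I_2,I_3\}$.
\item[\textup{(T3)}] $K\cap I_i(V)=\emptyset$.
\item[\textup{(T4)}] $B_{i,n}\subset\{|A|<1\}\cup E_i$ for $2\le n\le\ell_i/2$.
\item[\textup{(T5)}] $E_i\cap h(K\cup E_{i'})=\emptyset$ for all $h$, and $E_i\cap h(B\cup E_i)=\emptyset$ for $h\notin\{1,I_i\}$.
\end{enumerate}
Then $\rho_\alpha$ is a discrete embedding.
\end{thm}

\begin{proof}
The definition of $K$ gives
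\begin{equation}\label{eq:landing}
x\notin K\ \text{ and }\ I_1x\in B\quad\Longrightarrow\quad I_1x\in U .
\end{equation}
In particular, $x\notin V$ implies $I_1x\in U$.

Let $g\in\Gamma\setminus\Gamma_0$. Write $g=h_m\varepsilon_1h_{m-1}\cdots h_1\varepsilon_1h_0$ with $h_j\in\Gamma_0$ and $m\ge1$ minimal. Then $h_j\ne1$ for $0<j<m$. Moreover, every subword $\varepsilon_1(\varepsilon_i\varepsilon_1)^{n-1}$ has $n\le\ell_i/2$. Indeed, otherwise there is such a subword with $n=\lfloor\ell_i/2\rfloor+1$. It equals $\varepsilon_i(\varepsilon_1\varepsilon_i)^{\ell_i-n}$, which contains fewer letters $\varepsilon_1$.

Put $x_0=0$ and $x_{j+1}=I_1h_jx_j$. We claim that for $1\le j\le m$,
\begin{equation}\label{eq:claim}
x_j\in U,\qquad\text{or else}\qquad j\ge2,\ \ h_{j-1}=I_i\ \text{ and }\ x_j\in E_i\ \text{ for some }i .
\end{equation}
For $j=1$ this follows from (T1) and \eqref{eq:landing}. Assume it for all indices up to some $j<m$.

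Suppose first that $h_j\notin\{I_2,I_3\}$. If $x_j\in U$, then $x_{j+1}\in U$ by (T2). If $x_j\in E_i$, then $h_jx_j\notin V$ by (T5), so again $x_{j+1}\in U$.

Now suppose that $h_j=I_i$. By (T3) and (T5), $h_jx_j\notin K$. By \eqref{eq:landing} it is enough to show that $x_{j+1}\in B\cup E_i$. Let $l\ge1$ be the least index with $h_l=\dots=h_j=I_i$. Then $j-l+2\le\ell_i/2$, and $x_l\in U\cup E_{i'}$ by \eqref{eq:claim}. We choose a point $y$ and an integer $n$ as follows.
\begin{itemize}
\item If $x_l\notin B$, put $y=I_ix_l$ and $n=j-l+1$. Here $x_l\in K\cup E_{i'}$, so $y\notin B\cup E_i$ by (T3) and (T5).
\item If $x_l\in B$, put $y=I_1x_l=h_{l-1}x_{l-1}$ and $n=j-l+2\ge2$. Then $|A(y)|\ge1$. Either $y=0$, or $h_{l-1}\notin\{1,I_i\}$ and $x_{l-1}\in V\cup E_2\cup E_3$. So $y\notin E_i$ by (T1) or (T5).
\end{itemize}
In both cases $x_{j+1}=\sigma_{i,n}y$, and $y\notin B_{i,n}$, by (T4) if $n\ge2$ and directly if $n=1$. Hence $x_{j+1}\in B_{i,n}\subset B\cup E_i$. This proves \eqref{eq:claim}.

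We have $\rho_\alpha(g)(0)=h_mx_m$, and $\Gamma_0$ acts by unitary maps. By (T1) there is a ball about $0$, independent of $g$, that does not contain $\rho_\alpha(g)(0)$. Since $\Gamma_0$ is finite and acts faithfully, $\rho_\alpha$ is injective and has discrete image.
\end{proof}

\section{The half-space construction}\label{sec:ball}

\begin{lemma}[Reflections]\label{lem:refl}
If $j\not\equiv0,1\pmod p$, then $B\cap f_j(B)=\emptyset$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:WA}, $|\nn+f_j\nn|^2=4(1+t^2-|a_j|^2)\le4t^2$. So for $z\in\BB$,
\[
\Re\bigl(A(z)+A(f_jz)\bigr)=2C-2t\Re(z,\nn+f_j\nn)>2C-4t^2=2 .\qedhere
\]
\end{proof}

\begin{lemma}[Rotations]\label{lem:rot}
Let $1\le j\le p/2$ and $z\in\BB$. Write $A=A(z)$ and $A'=A(R^{-j}z)$.
\begin{enumerate}
\item If $\Re(e^{i\psi}A)\le\Lambda$ and $\Re(e^{-i\psi}A')\le\Lambda$, where $\Lambda\le C\cos\psi$, then
\[
\Re(e^{-2i\psi}\Xi_j)\le2\Lambda\cos\psi-\frac{(\Lambda-\cos\psi)^2}{2t^2}.
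\]
\item If $\Re A+|A|\le\Lambda_0$ and $\Re A'+|A'|\le\Lambda_0$, where $\Lambda_0\le2.4$, then $|\Xi_j|\le\Lambda_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Adding the two inequalities gives $C\cos\psi-\Lambda\le t\,|e^{-i\psi}\nn+e^{i\psi}R^j\nn|$. Squaring,
\[
(C\cos\psi-\Lambda)^2\le(C^2-1)\cos^2\psi-2t^2\Re(e^{-2i\psi}\Xi_j),
\]
which rearranges to the claim.

(2) Take $\psi=\frac12\arg\Xi_j\in[0,\pi/4]$ and $\Lambda=\Lambda_0/(2\cos\psi)$. For every $w\in\C$ we have $2\cos\psi\,\Re(e^{\pm i\psi}w)\le\Re w+|w|$. Also $2C\cos^2\psi\ge C>\Lambda_0$. So (1) applies.
\end{proof}

\begin{prop}[The initial range]\label{prop:initial}
If $\delta\ge\frac18$, then $B\cap h(B)=\emptyset$ for all $h\in\Gamma_0\setminus\{1,I_2,I_3\}$. Consequently \textup{(T2)} and \textup{(T3)} hold with $\HH=\emptyset$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:refl} we need only consider $h=R^j$ with $1\le j\le p/2$. By Lemma~\ref{lem:rot}(2) it suffices that $|\Xi_j|>2$. By Lemma~\ref{lem:invariants} this holds for all $j$ if $\delta\ge0.26$. If $\frac18\le\delta\le0.26$, then $p\ge6$, and it holds for $j\ge2$ because $3\cdot15.93/8>4$.

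It remains to treat $j=1$ and $\frac18\le\delta\le0.26$. Put $u=t^{-2}\in(0,1]$, so that $X=2\delta(1+u)$. If $B$ meets $R(B)$, then Lemma~\ref{lem:rot}(1) with $\psi=\pi/3$ and $\Lambda=1$ gives $\frac{\sqrt3}2Y\le1-\frac u8+\frac X2$. By \eqref{eq:Xi},
\[
\tfrac34\bigl(15.93\,\delta-X^2\bigr)-\bigl(1-\tfrac u8+\tfrac X2\bigr)^2\le0 .
\]
The left side is concave in each of $\delta$ and $u$. At $(\delta,u)=(\frac18,0)$, $(\frac18,1)$, $(0.26,0)$, $(0.26,1)$ it exceeds $0.18$, $0.04$, $1.3$, $0.3$ respectively. This is a contradiction.

With $\HH=\emptyset$ we have $K=\emptyset$ and $U=V=B$, so the last assertion follows.
\end{proof}

\section{A wall through the vertex}\label{sec:wall}

In this section $\delta<\frac18$. By Lemma~\ref{lem:WA} we have $\pa\le\delta_A\le\delta$ and $\epsilon\le\frac12$.

\subsection{The parameters}

\begin{lemma}\label{lem:Y}
We have $16\delta-16\delta^2\le Y^2\le16\delta-4\delta^2$.
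\end{lemma}

\begin{proof}
By \eqref{eq:XY}, the upper bound says that $S^2+2S\delta\ge4S_2$. This holds because $S^2\ge3S_2$ and $\delta\ge\pa\ge S/3$.

The lower bound says that $(3\delta+S)(\delta-S)+4S_2\ge0$. This expression increases with $\delta$ for $\delta\ge S/3$, so we may take $\delta=\delta_A$. Then $S-\delta=\frac32\pc+2\pa\pb$ and $3\delta+S\le4\pa+4\pb-\frac12\pc$, and the expression is at least
\[
4\pa\pb-2\pc(\pa+\pb)+\tfrac34\pc^2-4\pa\pb(2\pa+2\pb+\pc).
\]
This decreases for $\pc\in[0,\pb]$, and at $\pc=\pb$ it equals $\pb\,(2\pa-\frac54\pb-8\pa^2-12\pa\pb)$. The last factor is concave in $\pa$, and it is nonnegative at $\pa=\pb$ and at $\pa=\frac18$.
\end{proof}

For the rest of the section assume also that $W_B$ is not elliptic. Its eigenvalues can then be written as $e^{-2i\gamma}$ and $-e^{\pm d+i\gamma}$ with $d,\gamma$ real \cite[\S6.2]{G}. Put
\[
\kappa=\cosh d\ge1,\qquad k=\cos\gamma,\qquad m=\kappa-k,\qquad \mu=-e^{2i\gamma}.
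\]
By \eqref{eq:trace} we can choose the sign of $\gamma$ so that
\begin{equation}\label{eq:T}
1+4\delta+2iY=1-4\pa+2\Xi=2\kappa e^{i\gamma}+\bar\mu .
\end{equation}
The real and imaginary parts read
\begin{equation}\label{eq:km}
2\delta=km,\qquad Y=(m+2k)\sin\gamma .
\end{equation}
In particular $k>0$, $m>0$ and $\sin\gamma\ge0$.

\begin{lemma}\label{lem:param}
We have $m\ge2k$, $\ \frac14\le k\le\sqrt\delta$, $\ \delta\ge\frac3{32}$ and $|\Xi|^2\ge\frac32+\frac34\pa+4\pa^2$. Moreover $|\Xi_j|>2.4$ for $2\le j\le p/2$.
\end{lemma}

\begin{proof}
By \eqref{eq:km} and Lemma~\ref{lem:Y},
\begin{align*}
0&\le Y^2-16\delta+16\delta^2=(m-2k)\bigl[(1+3k^2)m-2k(1-k^2)\bigr],\\
0&\ge Y^2-16\delta+4\delta^2=(\kappa-3k)^2-4k^3\kappa .
\end{align*}
Since $m\ge1-k$, the square bracket is at least $(1-k)^3$, and it equals $4m$ if $k=1$. So it is positive. Hence $m\ge2k$ and $k^2\le\delta$. If $k<\frac14$, then $(\kappa-3k)^2>\kappa/16>4k^3\kappa$, contrary to the second line. So $k\ge\frac14$.

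It follows that $2\delta\ge k(1-k)\ge\frac3{16}$ and $Y^2\ge(1-k^2)(1+k)^2\ge\frac{375}{256}$. Together with $X\ge\frac3{16}+2\pa$ this gives the bound on $|\Xi|^2$. Finally, since $\pa\le\frac18$,
\[
|\Xi_j|^2\ge4(1-\pa)|\Xi|^2\ge6-3\pa+11\pa^2\ge6-\tfrac9{44}>2.4^2 .\qedhere
\]
\end{proof}

The size of the caps is governed by the following quantities:
\[
\eta=\epsilon\,(\nn,R\nn)=1-\epsilon\,\Xi,\qquad M=\kappa-\Re(\eta e^{i\gamma}),\qquad \nu=t\sqrt{1-|\eta|^2}=2c_p\sqrt{\delta(1-\beta^2)} .
\]

\begin{lemma}\label{lem:ratio}
We have $M>0$ and $\nu\le\frac{\sqrt3}2M$.
\end{lemma}

\begin{proof}
By \eqref{eq:km} and $X\ge km$,
\[
M=m+\epsilon\,(kX-Y\sin\gamma)\ge(1-2\epsilon)m+\epsilon\,(\kappa-3k+2k^2\kappa)\ge(1-2\epsilon)m+\tfrac29\epsilon .
\]
The last step uses $\kappa\ge1$ if $k\le\frac13$, and $\kappa\ge3k$ if $k\ge\frac13$. By \eqref{eq:beta} and $\pb\le\pa$,
\[
\nu\le2\sqrt\delta\,\bigl(1-2\epsilon+\epsilon(2\pb+s_q)\bigr)\le2\sqrt\delta\,(1-2\epsilon)+0.051\,\epsilon .
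\]
Therefore
\[
\tfrac{\sqrt3}2M-\nu\ge(1-2\epsilon)\bigl(\tfrac{\sqrt3}2m-2\sqrt\delta\bigr)+0.14\,\epsilon .
\]
Since $m\ge2\sqrt\delta$, we have $\frac{\sqrt3}2m-2\sqrt\delta\ge-0.095$. So the right side is positive if $\epsilon\ge0.29$.

Let $\epsilon\le0.29$. It suffices to show that $x:=m/k\ge\frac83$, since then $\frac34m^2\ge4\delta$. We have $X=km/(1-\epsilon)$, so $X^2\le2k^2m^2$. Substituting this and \eqref{eq:km} in $X^2+Y^2\ge15.93\,\delta$ gives
\[
(x-2)^2+0.035\,x\ge k^2\bigl((x+2)^2-2x^2\bigr).
\]
If $2\le x<\frac83$, the left side is less than $0.54$. But then $k=\kappa/(1+x)\ge\frac3{11}$, and the right side is at least $\frac9{121}\cdot\frac{68}9>0.56$.
\end{proof}

\subsection{The wedge and the two caps}
Put $A_\pm(z)=A(R^{\mp1}z)$, and define subsets of $\BB$ by
\[
\HH_+=\{|A_+-\bar\mu|\le|A-\mu|\},\qquad \HH_-=\{|A_--\mu|\le|A-\bar\mu|\},\qquad \HH=\HH_+\cup\HH_- .
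\]
The boundary of $\HH_+$ is the \emph{wall}, and $\WW=\BB\setminus\HH$ is the wedge between the wall and its image under $R^{-1}$. Let $K$, $V$ and $U$ be as in Theorem~\ref{thm:criterion}. The set $K$ is the union of the two \emph{caps} $I_1(B\cap\HH_\pm)$.

Replacing $R,\Xi,\eta,\gamma,\mu$ by $R^{-1},\bar\Xi,\bar\eta,-\gamma,\bar\mu$ exchanges $\HH_+$ and $\HH_-$, preserves $M$ and $\nu$, and conjugates \eqref{eq:T}. So in the next two lemmas it is enough to treat one sign.

\begin{lemma}[The caps]\label{lem:caps}
At every point of $K$,
\[
1\le|A|\le1.62,\qquad \Re A\le\tfrac67,\qquad \Re A+|A|\le2.4 .
\]
\end{lemma}

\begin{proof}
Let $z\in B\cap\HH_+$, and write $A=A(z)$. Decomposing $z$ along $\nn$ and $\nn^\perp$ gives
\[
\bigl|A_+(z)-C-\eta(A-C)\bigr|\le\varrho,\qquad\text{where}\quad \varrho^2=(1-|\eta|^2)\bigl(C^2-1-|A-C|^2\bigr).
\]
Here $\varrho\le2\nu\sqrt{\Re A}$, because $C^2-1-|A-C|^2=4t^2\Re A-|A-1|^2$. Put $L=\eta(A-C)+C-\bar\mu$. Since $z\in\HH_+$, we have $|L|\le|A-\mu|+\varrho$.

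By \eqref{eq:XY} and \eqref{eq:T}, $C(1-\eta)=(2-\epsilon)\Xi=2\kappa e^{i\gamma}+\bar\mu-\bar\eta$. This yields the identity
\[
|L|^2-|A-\mu|^2-\varrho^2=4M\bigl(\kappa-\Re(e^{i\gamma}A)\bigr).
\]
Indeed, the terms in $|A|^2$ cancel. The linear part is $2\Re(wA)$ with $w=\eta(C-\mu)-C+\bar\mu=-2Me^{i\gamma}$. The constant term is $|2\kappa e^{i\gamma}-\bar\eta|^2-|\eta|^2=4\kappa M$. The left side of the identity is at most $2\varrho|A-\mu|$, so Lemma~\ref{lem:ratio} gives
\[
\kappa-\Re(e^{i\gamma}A)\le\tfrac{\sqrt3}2\,|A-\mu|\sqrt{\Re A}.
\]
Let $Z=x+iy=1/A$ be the value of $A$ at the point $I_1z$ of $K$. Then $|Z|\ge1$ and $x>0$. Multiplying by $2|Z|^2$, we obtain for every $\theta>0$
\[
2\kappa|Z|^2-2\Re(e^{-i\gamma}Z)\le\sqrt{3x}\,|Z-\bar\mu|\le\theta|Z-\bar\mu|^2+\frac{3x}{4\theta}.
\]
That is,
\begin{equation}\label{eq:disc}
(2\kappa-\theta)|Z|^2+\Bigl(2\theta(1-2k^2)-2k-\frac3{4\theta}\Bigr)x-2(1-2k\theta)\,y\sin\gamma\le\theta .
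\end{equation}

Take $\theta=1/(2k)$. Then \eqref{eq:disc} becomes $(4k\kappa-1)|Z|^2+(2-11k^2)x\le1$. Since $4k\kappa\ge1$ and $k^2<\frac18$,
\[
x\le\frac{2-4k\kappa}{2-11k^2}\le\frac67 .
\]
The last inequality says that $14k\kappa\ge1+33k^2$. It follows from $\kappa\ge1$ if $\frac14\le k\le\frac13$, and from $\kappa\ge3k$ if $k\ge\frac13$.

Now take $\theta=1$. The coefficient of $x$ is $\frac54-2k-4k^2>0$, and $0\le2(1-2k)\le1$. So $|Z|^2\le1+|y|$, and hence $|Z|\le1.62$. If $|Z|\le1.54$, then $x+|Z|\le\frac67+1.54<2.4$. Otherwise $x^2\le|Z|^2-(|Z|^2-1)^2<\frac12$, and again $x+|Z|<2.4$.
\end{proof}

\begin{lemma}[The wedge]\label{lem:wedge}
We have $I_1R^{\pm1}(\WW)\subset U$.
\end{lemma}

\begin{proof}
Let $w\in R(\WW)$ and $z=I_1w$. The condition $R^{-1}w\notin\HH_-$ says that
\begin{equation}\label{eq:strict}
|A_+(w)-\bar\mu|<|A(w)-\mu| .
\end{equation}
So $w\in\HH_+$. If $w\in B$, then $z\in K$, and otherwise $z\in B$. Thus $z\in V$, and it remains to show that $z\notin\HH$.

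From \eqref{eq:reflection} and $R+R^{-1}=2\cos2\phi$ we get
\begin{align*}
A(z)A_+(w)+A_-(z)&=C\bigl(A(z)+1\bigr)+2\bigl(A(z)-C\bigr)\cos2\phi+\bigl(1-A(z)\bigr)(C+1-2\Xi)\\
&=(1+4\delta+2iY)A(z)+1+4\delta-2iY .
\end{align*}
By \eqref{eq:T} this is the recurrence
\[
A(z)\bigl(A_+(w)-\bar\mu\bigr)+\bigl(A_-(z)-\mu\bigr)=2\kappa e^{i\gamma}\bigl(A(z)-\bar\mu\bigr).
\]
By \eqref{eq:strict} and $A(z)A(w)=1$, the first term has modulus less than $|A(z)-\bar\mu|$. Since $\kappa\ge1$, the second term has modulus greater than $|A(z)-\bar\mu|$. So $z\notin\HH_-$.

Let $\mathcal F$ be the Hermitian form on $\C^3$ that equals $|A-\mu|^2-|A_+-\bar\mu|^2$ on vectors with last coordinate $1$. On $C_1$ we have $A=1$, so $C_1$ misses $\HH_+$ by Lemma~\ref{lem:caps}. That is, $\mathcal F<0$ on the negative vectors of $N_1^\perp$. Also
\[
\mathcal F(N_1)=t^2\bigl(|1+\mu|^2-|2\Xi-1-\bar\mu|^2\bigr)\le0,
\]
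because $|1+\mu|=2\sin\gamma$ and $\Im(2\Xi-\bar\mu)=2\kappa\sin\gamma$. The points $w$ and $z$ have lifts $u+\xi N_1$ and $u-\xi N_1$, where $u\in N_1^\perp$ is negative and $\xi\in\C$. The values of $\mathcal F$ on these lifts add up to $2\mathcal F(u)+2|\xi|^2\mathcal F(N_1)<0$. As $w\in\HH_+$, it follows that $z\notin\HH_+$.
\end{proof}

\begin{lemma}[Mirror images of the caps]\label{lem:cones}
For every $j$ we have $K\cap f_j(V)=\emptyset$.
\end{lemma}

\begin{proof}
Suppose that $\Re A(z)\le\lambda$, where $0<\lambda\le1$. The Euclidean angle $\vartheta$ between $z$ and $\nn$ satisfies $\cos\vartheta\ge(C-\lambda)/\sqrt{C^2-1}$. So $\vartheta$ is acute and $\sin^2\vartheta\le2\lambda/(C+1)=\lambda\epsilon$. We may take $\lambda=\frac67$ on $K$ and $\lambda=1$ on $V$.

If $K$ meets $f_j(V)$, the triangle inequality for angles and Lemma~\ref{lem:invariants} give
\[
\sqrt{1-\beta^2}\ge\epsilon\,(\nn,f_j\nn)\ge\sqrt{(1-\epsilon)(1-\tfrac67\epsilon)}-\sqrt{\tfrac67}\,\epsilon\ge1-1.86\,\epsilon .
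\]
By concavity, the last step need only be checked at $\epsilon=0$ and $\epsilon=\frac12$.

Put $w=1-1.992\,\epsilon>0$. We have $w\pa\le(1-\epsilon)\pa=\delta\epsilon$, so $w\pa/(1-\pa)\le\epsilon/7$. Also $\epsilon\pb^2/\pa\le\pb^2/\delta<0.0002$. So \eqref{eq:beta} gives
\[
1-\beta^2\le w^2+\tfrac17w\epsilon+0.0002\,\epsilon .
\]
On the other hand, $(1-1.86\,\epsilon)^2\ge w^2+0.264\,w\epsilon+0.017\,\epsilon^2$. This is strictly larger, because $w+2\epsilon\ge1$. We have a contradiction.
\end{proof}

\begin{prop}\label{prop:wall}
If $\delta<\frac18$ and neither $W_A$ nor $W_B$ is elliptic, then \textup{(T2)} and \textup{(T3)} hold with $\HH=\HH_+\cup\HH_-$.
\end{prop}

\begin{proof}
Lemma~\ref{lem:cones} gives (T3), and Lemma~\ref{lem:wedge} gives (T2) for $h=R^{\pm1}$. For the other $h\notin\{1,I_2,I_3\}$ it suffices, by \eqref{eq:landing}, that $V\cap h(V)=\emptyset$. For reflections this follows from Lemmas~\ref{lem:refl} and~\ref{lem:cones}. For rotations it follows from Lemmas~\ref{lem:rot}(2) and~\ref{lem:param}, since $\Re A+|A|\le2.4$ on $V$.
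\end{proof}

\section{The other two vertices and the proof of Theorem~\ref{thm:main}}\label{sec:vertices}

We construct $E_2$ and write $\ell=\ell_2$. The only facts used are
\begin{equation}\label{eq:facts}
|a_0|=c_\ell\ \text{ with }\ \ell\ge50,\qquad |a_j|\ge c_q\ge c_p\ \text{ for all }j,\qquad t^2\ge0.99,\qquad \delta\ge\tfrac3{32}.
\end{equation}
They hold by Lemma~\ref{lem:WA} if $\delta\ge\frac18$, and by Lemmas~\ref{lem:WA} and~\ref{lem:param} in the setting of Section~\ref{sec:wall}. They remain true, with $\ell=\ell_3$, after the real orthogonal change of coordinates that exchanges $\mm_0$ and $\mm_1$. So the same construction gives $E_3$.

\subsection{The box}
Recall that $\nn$ has coordinates $a_0$ and $a_\perp$, so $|a_\perp|^2=t^2+s_\ell^2$. Put
\[
P=t^2-t\bar a_\perp z_2,\qquad Q=-t\bar a_0z_1,\qquad\text{so that}\qquad A=1+2(P+Q).
\]
The reflection $I_2$ fixes $P$ and changes the sign of $Q$. Both functions vanish at the common point $v$ of $C_1$ and $C_2$. This point has coordinates $0$ and $t/\bar a_\perp$, and it lies on $\partial\BB$ if $\ell=\infty$. Define
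\[
E_2=\{z\in\BB:\ |P|\le0.058,\ |Q|\le0.097\}.
\]
This set is invariant under $I_2$, and $|A-1|\le0.31$ on it.

\begin{lemma}\label{lem:box}
For $2\le n\le\ell/2$ we have $B_{2,n}\subset\{|A|<1\}\cup E_2$.
\end{lemma}

\begin{proof}
Put $[n]=\sin(n\pi/\ell)/s_\ell$, or $[n]=n$ if $\ell=\infty$. The reflection $\sigma_{2,n}$ has the unit polar vector $N=[n]N_1-[n-1](a_0/c_\ell)N_2$. Hence
\[
A_N=1+2[n]^2Z,\qquad Z=P+\lambda Q,\qquad \lambda=1-\frac{[n-1]}{c_\ell\,[n]} .
\]
Here $\lambda=\tan(\pi/\ell)\cot(n\pi/\ell)$, or $\lambda=1/n$ if $\ell=\infty$. In either case $0\le\lambda\le\frac12$.

For every $z\in\BB$,
\[
|Q|^2\le t^2|z_1|^2\le t^2-\frac{|t^2-P|^2}{t^2+s_\ell^2}\le\frac{t^2}{t^2+s_\ell^2}\,(s_\ell^2+2\Re P),
\]
and so
\begin{equation}\label{eq:ballPQ}
|Q|^2\le s_\ell^2+2\Re P .
\end{equation}
Suppose that $|A_N(z)|\le1\le|A(z)|$. These two inequalities say that
\[
\Re Z\le-[n]^2|Z|^2,\qquad -\Re(P+Q)\le|P+Q|^2\le\bigl(|Z|+(1-\lambda)|Q|\bigr)^2 .
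\]
Since $(1-\lambda)P=Z-\lambda(P+Q)$, they turn \eqref{eq:ballPQ} into
\[
\frac{2([n]^2-\lambda)}{1-\lambda}\,|Z|^2-4\lambda|Z||Q|+\bigl(1-2\lambda(1-\lambda)\bigr)|Q|^2\le s_\ell^2 .
\]
For $n=2$ the first coefficient is $16c_\ell^4-4c_\ell^2+2>13.8$. For $n\ge3$ it is at least $2[3]^2>17$. Thus
\[
13.8\,|Z|^2-2|Z||Q|+\tfrac12|Q|^2\le s_\ell^2 .
\]
On this ellipse, $x|Z|+y|Q|$ is at most $s_\ell\sqrt{(\frac12x^2+2xy+13.8\,y^2)/5.9}$. Therefore
\[
|Q|\le1.53\,s_\ell<0.097,\qquad |P|\le|Z|+\tfrac12|Q|\le0.92\,s_\ell<0.058 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:far}
If $z\in E_2$ and $h\in\Gamma_0\setminus\{1,I_2\}$, then
\[
\Re A(hz)>\tfrac67,\qquad |A(hz)-1|>0.7,\qquad |A(hz)|>1 .
\]
\end{lemma}

\begin{proof}
Since $E_2$ is invariant under $I_2$, we may assume that $h=f_j$ with $1\le j\le p-1$. We first evaluate the affine function $A\circ f_j$ at $v$:
\[
\zeta:=A(f_jv)=1+4t^2\sin j\phi\ \overline{a_j/a_\perp},\qquad a_j=a_0\cos j\phi+a_\perp\sin j\phi .
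\]
The inequalities $|a_{\pm1}|\ge c_p|a_0|$ give $|\Re(a_0/a_\perp)|\le\frac12\tan\phi$. Also $|\cot j\phi|\le\cot\phi$. So by \eqref{eq:facts},
\begin{equation}\label{eq:zeta}
\Re\zeta\ge1+2t^2\sin^2j\phi\ge1+2\delta\ge\tfrac{19}{16},\qquad |\zeta-1|\ge4\sqrt\delta\,c_q\,\frac t{|a_\perp|}>1.2 .
\end{equation}

Let $b_1,b_2$ be the coordinates of $f_j\nn$. Then $|b_1|=|a_{2j}|\ge c_q$, so $|b_2|^2\le t^2+\pb$. Since $|v|\le1$, we also have
\[
\Re\zeta\ge C-2t|b_2|\ge C-t^2-|b_2|^2=|b_1|^2 .
\]
Now $A(f_jz)-\zeta=-2t\,(z-v,f_j\nn)$. Hence, for $z\in E_2$,
\[
|A(f_jz)-\zeta|\le2|Q|\,\frac{|b_1|}{|a_0|}+2|P|\,\frac{|b_2|}{|a_\perp|}\le0.195\sqrt{\Re\zeta}+0.117 .
\]
We combine this with \eqref{eq:zeta} and with $\Re\zeta\le1+|\zeta-1|$. The resulting lower bounds increase with $\Re\zeta$ and $|\zeta-1|$ respectively, so
\begin{align*}
\Re A(f_jz)&\ge\tfrac{19}{16}-0.195\sqrt{\tfrac{19}{16}}-0.117>0.858>\tfrac67,\\
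|A(f_jz)-1|&\ge1.2-0.195\sqrt{2.2}-0.117>0.7 .
\end{align*}
The third claim follows from $|A|^2=|A-1|^2+2\Re A-1$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
At $\alpha=\pi$ we have $|a_2|=c_r+2c_pc_q>1$ and $\operatorname{tr}W_B=-1-4\delta<-3$, so both words are loxodromic there. Hence they have infinite order in $\Gamma$. An elliptic element of a discrete group has finite order. This proves necessity.

Suppose that neither word is elliptic. Take $\HH=\emptyset$ if $\delta\ge\frac18$, and $\HH=\HH_+\cup\HH_-$ if $\delta<\frac18$. We verify the hypotheses of Theorem~\ref{thm:criterion} for the boxes $E_2$ and $E_3$.

On $V\cup E_2\cup E_3$ we have $|A|\le1.62$, whereas $A(0)=C\ge2.98$. This gives (T1). Propositions~\ref{prop:initial} and~\ref{prop:wall} give (T2) and (T3). Lemma~\ref{lem:box} gives (T4).

For (T5), let $z\in E_i$. If $h\notin\{1,I_i\}$, the three inequalities of Lemma~\ref{lem:far} show in turn that $hz\notin K$, that $hz\notin E_2\cup E_3$, and that $hz\notin B$. As $E_i$ is invariant under $I_i$, it remains to show that $z\notin K\cup E_{i'}$. On $K$ we have $|A-1|^2\ge2-2\Re A\ge\frac27>0.31^2$, so $z\notin K$. If $z\in E_{i'}$, then $I_{i'}z\in E_{i'}$, which we have just excluded.

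So $\rho_\alpha$ is a discrete embedding by Theorem~\ref{thm:criterion}.
\end{proof}

\appendix
\section{The interval of discrete embeddings}\label{app:interval}

\begin{proof}[Proof of Theorem~\ref{thm:interval}]
The value $\delta_A$ is attained for some $\alpha\in(0,\pi)$, because $|2c_pc_q-c_r|<1<2c_pc_q+c_r$. By Lemma~\ref{lem:WA} we need only consider $\delta\ge\delta_A$. If also $\delta\ge\frac18$, then $\rho_\alpha$ is a discrete embedding, since the proof above makes no use of $W_B$ in that range.

Let $\delta_A\le\delta<\frac18$. On $(0,\sqrt\delta\,]$ the function
\[
F(k)=(1-k^2)\bigl(2k+2\delta/k\bigr)^2
\]
decreases from $\infty$ to $16\delta(1-\delta)$. By Lemma~\ref{lem:Y} there is a unique $k$ in this interval with $F(k)=Y^2$. Put $\kappa=k+2\delta/k\ge3\sqrt\delta$ and $\gamma=\arccos k$. Then \eqref{eq:T} holds. If $W_B$ is not elliptic, Lemma~\ref{lem:param} shows that these are the numbers $k,\kappa$ of Section~\ref{sec:wall}, and so $\kappa\ge1$.

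Conversely, the trace of $W_B$ determines its eigenvalues. If $\kappa>1$, then $W_B$ is loxodromic. If $\kappa=1$, it has a repeated eigenvalue with real part $-k$. On the plane $N_1^\perp$ the map $(R^{\pm1}\oplus1)I_1$ agrees with $-(R^{\pm1}\oplus1)$. So an eigenspace of dimension at least two would force $k\in\{1,\cos2\phi\}$. This is impossible, because $k^2<\frac18$ and $\cos2\phi=1-2\pa>\frac34$. Hence $W_B$ is parabolic.

If $\delta>\frac19$, then $\kappa>1$. If $\delta\le\frac19$, define $k_0\le\frac13$ by $k_0(1-k_0)=2\delta$; then $k_0\le\sqrt\delta$. Both $F(k)$ and $k+2\delta/k$ decrease on $(0,\sqrt\delta\,]$, so $\kappa-1$ has the sign of
\[
Y^2-F(k_0)=Y^2-(1-k_0)(1+k_0)^3 .
\]
The derivative of this with respect to $\delta$ is $16-8(S+\delta)-4(1+k_0)^2>0$. By Theorem~\ref{thm:main}, the discrete embeddings therefore form an interval $[\alpha_c,\pi]$.

If $p\le9$, then $\delta_A\ge0.99\,s_9^2>\frac19$. So the endpoint is $\delta=\delta_A$, where $W_A$ is parabolic. If $p\ge10$, then $\pa<0.0955$, and at $\delta=\delta_A$ formula \eqref{eq:Xi} gives
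\[
|\Xi|^2\le16\delta_A\le16\pa+0.064<\tfrac32+\tfrac34\pa+4\pa^2 .
\]
By Lemma~\ref{lem:param}, $W_B$ is elliptic there. So the endpoint is the parameter with $\kappa=1$, where $W_B$ is parabolic.
\end{proof}

\end{document}
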